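\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sH}{\mathscr H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Absolutely continuous spectrum on covers of surfaces]{Absolutely continuous spectrum and Poisson kernel expansions on universal covers of closed surfaces}
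\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on the universal cover of a closed Riemannian surface of negative Euler characteristic, the Laplacian plus any smooth periodic potential has purely absolutely continuous spectrum and a locally bounded density of states. There is no restriction on the curvature or on the energy. We deduce a unitary Fourier transform, built from vector-valued Poisson kernels indexed by the energy and the boundary circle, and we show that the spectral decomposition splits $L^2$ into irreducible representations of the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of results}
This paper determines the spectral type of the Laplacian on the universal cover of a closed surface of variable curvature.

Let $(M,g)$ be a smooth closed connected surface of negative Euler characteristic, with fundamental group $\Gamma$ and universal cover $\widetilde M$. Given a smooth $\Gamma$-invariant function $V:\widetilde M\to\R$, we consider the self-adjoint operator
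\[
H=-\Delta_g+V \qquad\text{on}\qquad \sH=L^2(\widetilde M,dv_g).
\]
If $\cF$ is a relatively compact fundamental domain, the density of states measure is
\[
\mu(I)=\int_{\cF}\one_I(H)(x,x)\,dv_g(x).
\]

Anantharaman and Sabri \cite{AS} expanded Schr\"odinger operators on trees in Poisson kernels, in the regions where the spectrum is purely absolutely continuous. They asked for a similar theory on $\widetilde M$ when the curvature is negative but not constant. The obstacle they identified is that the spectral type of $\Delta_g$ was unknown.

Our main result, Theorem~\ref{t:main}, states that for every bounded interval $I_0$ there is $C$ such that
\begin{equation}\label{e:lip}
\mu(I)\le C|I| \qquad\text{for all Borel sets } I\subset I_0 .
\end{equation}
Consequently, \emph{the spectrum of $H$ is purely absolutely continuous}, for every metric $g$ and every potential $V$. The torus was treated by Morame \cite{Mo}. So the Laplacian on the universal cover is purely absolutely continuous for every closed surface with infinite fundamental group.

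In Theorem~\ref{t:fourier} we then construct eigenfunctions $P_{E,\xi}$ of $H$, indexed by the energy and by the points $\xi$ of the boundary $\partial\widetilde M$, and measures $\nu_E$ such that
\[
F(H)(x,y)=\int_\R\int_{\partial\widetilde M}F(E)\,\langle P_{E,\xi}(x),P_{E,\xi}(y)\rangle\,d\nu_E(\xi)\,dE .
\]
These Poisson kernels describe the Green function near $\xi$, and the associated Fourier transform is unitary. Unlike those of \cite{AS}, they are allowed to be vector-valued. Finally, Theorem~\ref{t:irr} shows that the generalized eigenspace at almost every energy is zero or an irreducible representation of $\Gamma$. For the Laplacian in constant curvature these two results are due to Helgason \cite{Hel} and to Cowling and Steger \cite{CS}.

The proof of \eqref{e:lip} goes as follows. If the bound fails, a limit of rescaled spectral projectors gives an invariant space of solutions of $Hu=Eu$ which carry no flux through any part of the boundary. We show that $H-E$ is then the corner of a $2\times2$ block operator whose kernel has von Neumann dimension at least one. This kernel survives when we conjugate by $e^{t\varphi}$, where $d\varphi$ is a harmonic form on $M$. Letting $t\to+\infty$ localizes the problem at a zero of $d\varphi$, and yields a pointwise identity which the solutions cannot satisfy.

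\begin{rem}
The theorem is specific to functions: the Hodge Laplacian on $1$-forms of $\widetilde M$ has an infinite-dimensional kernel. Also, \eqref{e:lip} has no Euclidean analogue. On $\R^2$, a potential $V_0(x_1)+V_0(x_2)$, with $V_0$ periodic and not constant, produces logarithmic singularities in the density of states.
\end{rem}

\subsection{Background on absolute continuity}
In negative curvature, Martin kernels describe the positive eigenfunctions up to the bottom of the spectrum \cite{Anc,LL}. Inside the spectrum, the results known to us rest on Rellich-type identities \cite{Xa,DG}. The closest is due to Ballmann, Mukherjee and Polymerakis \cite{BMP}. They prove pure absolute continuity for Hadamard manifolds which are homogeneous, or negatively curved and asymptotically harmonic about a boundary point. For surfaces, either hypothesis forces constant curvature. Even for a periodic potential on the hyperbolic plane, absolute continuity is described as largely open in \cite{HLMSU}. Among discrete models, periodic operators on trees have no singular continuous spectrum \cite{ABS}, and regular hyperbolic tilings have no eigenvalues \cite{Na}. See \cite{BO} for the Anderson model on a hyperbolic lattice.

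Several of our tools are borrowed. The passage to complex quasimomenta is Thomas's method \cite{Th} for excluding eigenvalues on $\R^d$, and Filonov and Kachkovskiy \cite{FK} used it to study degenerate band edges. On $\R^d$, singular continuous spectrum is excluded by the analyticity of the Floquet eigenvalues, which is not available here. We continue kernels analytically by means of Brown's subharmonicity of the Fuglede--Kadison determinant \cite{Br}; see \cite{Liu} for twisted determinants in topology. Holomorphic Morse phases come from the Calder\'on problem \cite{Bu,GT}, and the Gaussian forms in Theorem~\ref{t:flux} are Witten's \cite{Wi}. Other sources are given where they are used.

\smallskip
\textbf{Open questions.} We do not prove that $P_{E,\xi}$ can be taken scalar, or that it is a pointwise limit of quotients of Green functions as on a tree. Nor do we prove that the density of $\mu$ is continuous. The argument uses holomorphic forms, and gives no information in dimension three or more.

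\section{Tempered eigenfunctions}

Passing to a double cover, we assume that $M$ is oriented. By uniformization, $\widetilde M$ is the unit disc $\D$ and $g=\varrho\,g_{hyp}$, where $g_{hyp}$ has curvature $-1$ and $\varrho$ is $\Gamma$-invariant. Thus $\partial\widetilde M=\partial\D$. The operators $\Delta$ and $*$, lengths, Sobolev spaces $W^k$ and integrals refer to $g_{hyp}$, unless $dv_g$ is written. Since $-\Delta\ge1/4$, the map $\Delta:W^2\to L^2$ is invertible. The equation $Hu=Eu$ reads
\[
Lu=0,\qquad L=-\Delta+q,\qquad q=\varrho\,(V-E).
\]
We write $o=0$, $r(x)=d(o,x)$, $|\gamma|=r(\gamma o)$ and $\gamma u=u\circ\gamma^{-1}$, and let $\Gamma$ act in the same way on forms. The product $\alpha\cdot\beta$ of $1$-forms is bilinear. Scalar products are antilinear in the first variable.

A \emph{module} is a unitary representation of $\Gamma$ contained in a multiple of $\ell^2=\ell^2(\Gamma)$. We use the von Neumann trace $\tr_\Gamma$ and dimension $\dim_\Gamma$ \cite[Chapter 1]{Lu}. One has $\dim_\Gamma\ell^2=1$, and
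\[
\dim_\Gamma\mathcal M=\dim_\Gamma\ker T+\dim_\Gamma\overline{\Ran T}
\]
for any bounded equivariant map $T$ from a module $\mathcal M$ to another. For $\lambda:\Gamma\to\C$ and a vector $b$ in a module, put $\lambda*b=\sum_\gamma\lambda(\gamma)\,\gamma b$. We call $b$ a \emph{bounded vector} if $\lambda\mapsto\lambda*b$ is bounded on $\ell^2$, and denote the norm of this map by $N(b)$. Bounded vectors are dense in every module, and are preserved by bounded equivariant maps. For functions on $\D$, we have
\begin{equation}\label{e:N}
N(b)\le\sum_\gamma\|b\|_{L^2(\gamma\cF)}\le C\|e^{5r/8}b\|_{L^2}.
\end{equation}

For $k:\Gamma\to\C$, let $\|k\|_{(p)}$ be the norm of the convolution by $k$ in the noncommutative $L^p$ space of the group von Neumann algebra. These norms increase with $p$ and satisfy H\"older's inequality. Moreover $\|k\|_{(2)}=\|k\|_{\ell^2}$ and $\|k\|_{(\infty)}=N(k)$. Put
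\[
\|k\|_B=\sup\Big\{\Big|\sum_\gamma k(\gamma)\lambda(\gamma)\Big| : \lambda\text{ finitely supported},\ \|\lambda\|_{(\infty)}\le1\Big\}.
\]
This is the norm of the reduced Fourier--Stieltjes algebra, and we recall its standard properties \cite{Ey}. It dominates the supremum norm, is lower semicontinuous under pointwise convergence, and equals $\|\cdot\|_{(1)}$ on $\ell^2$. A coefficient $\gamma\mapsto\langle\gamma a,b\rangle$ of a module has $B$-norm at most $\|a\|\|b\|$. Multiplying by such a coefficient of an arbitrary unitary representation increases the $B$-norm by a factor at most $\|a\|\|b\|$.

Haagerup's inequality for hyperbolic groups \cite{dH,Ni} and its dual form state that, for $R\ge1$ and $\lambda$ supported in $\{|\gamma|\le R\}$,
\begin{equation}\label{e:RD}
\|\lambda\|_{(\infty)}\le CR^{3/2}\|\lambda\|_{(2)},\qquad \sum_{|\gamma|\le R}|k(\gamma)|^2\le CR^3\|k\|_B^2 .
\end{equation}

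We say that a smooth function $u$ on $\D$ is \emph{tempered} if
\[
\|u\|_T=\sup_{y}\|\gamma\mapsto u(\gamma y)\|_B+\sup_X\|\gamma\mapsto du(\gamma X)\|_B<\infty,
\]
where $y$ runs over $\D$ and $X$ over unit tangent vectors. Then $[u]=|u|+|du|$ is bounded, and \eqref{e:RD} gives, uniformly in $y$,
\begin{equation}\label{e:growth}
\sum_{r(\gamma y)\le R}[u](\gamma y)^2+\int_{r\le R}[u]^2\le CR^3\|u\|_T^2 .
\end{equation}

\begin{lem}\label{l:temp}
Let $I_0$ be a bounded interval and $k\ge0$. For all Borel sets $I\subset I_0$ and all $u\in\Ran\one_I(H)$,
\[
\|u\|_{C^k(\D)}+\|u\|_T\le C_{I_0,k}\,\mu(I)^{1/2}\|u\|_{\sH}.
\]
\end{lem}
\begin{proof}
Let $(\phi_j)$ be an orthonormal basis of $\Ran\one_I(H)$. For all $n$ and $\gamma$ we have $\sum_j\int_{\gamma\cF}|H^n\phi_j|^2dv_g=\int_IE^{2n}d\mu(E)$. Interior elliptic estimates give $\sum_j\|\phi_j\|^2_{C^k(\cF)}\le C\mu(I)$ for each $k$. So the functionals on $\Ran\one_I(H)$ which evaluate $u$ or one of its derivatives at $y\in\cF$ have norm at most $C\mu(I)^{1/2}$. By invariance this holds at every $y$. Finally, $u(\gamma y)$ and $du(\gamma X)$ are the coefficients of $\sH$ between $u$ and the vectors representing these functionals.
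\end{proof}

Call $f\in C^2(\D)$ \emph{admissible} if $|df|+|\Delta f|\le Ce^{-3r/4}$. Such a function is bounded. The next lemma is proved by Cotlar's identity, as used for free groups by Mei and Ricard \cite{MR} and for hyperbolic groups by Mei \cite{Mei}.

\begin{lem}\label{l:cotlar}
If $f$ is admissible, multiplication by $m(\gamma)=f(\gamma y)$ is bounded for $\|\cdot\|_{(4)}$, uniformly in $y\in\D$.
\end{lem}
\begin{proof}
Right translations are isometries, so we may assume $y\in\cF$. Put $(x|x')=\frac12(r(x)+r(x')-d(x,x'))$. Along the geodesic from $x$ to $x'$, with arclength $s$, the triangle inequality gives $r\ge(x|x')+|s-s_0|$ for some $s_0$. Hence $|f(x)-f(x')|\le Ce^{-3(x|x')/4}$. If $\gamma=\gamma_1\gamma_2^{-1}$, then $(\gamma_1o|\gamma o)+(\gamma_2o|\gamma^{-1}o)=|\gamma|$. Therefore
\begin{equation}\label{e:cot}
\big(m(\gamma_1)-m(\gamma)\big)\overline{\big(m(\gamma_2)-m(\gamma^{-1})\big)}=O(e^{-3|\gamma|/4}).
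\end{equation}
Let $k$ be finitely supported, $n=mk$, and $k^*(\gamma)=\overline{k(\gamma^{-1})}$. Multiply \eqref{e:cot} by $k(\gamma_1)\overline{k(\gamma_2)}$ and sum over $\gamma_1\gamma_2^{-1}=\gamma$. This gives
\[
n*n^*=m\,(k*n^*)+m^*\,(n*k^*)-mm^*\,(k*k^*)+O\big(e^{-3|\gamma|/4}\,|k|*|k|^*\big).
\]
By \eqref{e:RD}, the last term has $\ell^2$ norm at most $C\|k\|_{(2)}^2$. Taking $\ell^2$ norms, we get $\|n\|_{(4)}^2\le C\|k\|_{(4)}\|n\|_{(4)}+C\|k\|_{(4)}^2$. We conclude by density.
\end{proof}

We can now prove a Green formula with no contribution from infinity.

\begin{lem}\label{l:green}
Let $v$ be a tempered solution of $Lv=0$, let $f$ be admissible, and let $e^{5r/8}b\in L^2$. Assume that $c(\gamma)=\int fv\,\gamma b$ belongs to $\ell^2$. If $(a,\lambda)\in W^2\oplus\ell^2$ and $La+\lambda*b=0$, then
\[
\int a\,L(fv)+\sum_\gamma\lambda(\gamma)c(\gamma)=0 .
\]
\end{lem}
\begin{proof}
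Note that $e^{r/16}b\in L^1$ and $L(fv)=-2df\cdot dv-v\Delta f\in L^2$. The solutions $(a,\lambda)$ form a module, so by continuity we may assume that $(a,\lambda)$ is a bounded vector. Restriction to an orbit is bounded from $W^2$ to $\ell^2$. Hence $\lambda$ and $\gamma\mapsto a(\gamma y)$ are bounded in $\|\cdot\|_{(\infty)}$, and thus in $\|\cdot\|_{(4)}$, uniformly in $y$.

We first make an observation. Suppose that functions $k_\eps$ on $\Gamma$ satisfy
\begin{equation}\label{e:keps}
\|k_\eps\|_B\le K\eps^{1/2},\qquad\|k_\eps\|_{(2)}\le K\eps^{-1/2}.
\end{equation}
Then $\|k_\eps\|_{(4/3)}\le\|k_\eps\|_{(1)}^{1/2}\|k_\eps\|_{(2)}^{1/2}\le K$. Also $k_\eps\to0$ pointwise as $\eps\to0$, hence weakly in $L^{4/3}$. By Lemma~\ref{l:cotlar}, whenever $\|n\|_{(4)}<\infty$,
\begin{equation}\label{e:obs}
\sum_\gamma f(\gamma y)\,n(\gamma)\,k_\eps(\gamma)\quad\text{is bounded by } CK\|n\|_{(4)}\text{ and tends to }0 .
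\end{equation}

For $0<\eps\le1/32$, take $\chi=\chi_\eps$, where $\chi_\eps(x)=(1-|x|^2)^\eps=\cosh(r(x)/2)^{-2\eps}$. A computation, valid for all $\eps>0$, gives
\begin{equation}\label{e:chi}
|d\chi_\eps|\le\eps\chi_\eps,\qquad-\Delta\chi_\eps=\eps(1-\eps)\chi_\eps+\eps^2\chi_{1+\eps}.
\end{equation}
The invariant kernel $\cosh(d(x,y)/2)^{-2\eps}=\chi_\eps(x)\chi_\eps(y)|1-x\bar y|^{-2\eps}$ is positive definite for all $\eps>0$, because $(1-z)^{-\eps}$ has positive Taylor coefficients. So it equals $\langle e_x,e_y\rangle$, where the $e_x$ are unit vectors in a unitary representation and $\gamma e_x=e_{\gamma x}$. We have $\chi(\gamma y)=\langle\gamma e_y,e_o\rangle$ and
\[
\|e_x-e_y\|^2\le4\eps\log\cosh(d(x,y)/2)\le\eps\,d(x,y)^2 .
\]
Combining this with \eqref{e:growth} and \eqref{e:chi}, we see that the three functions of $\gamma$
\[
d\chi(\gamma X)\,dv(\gamma X),\qquad(v\Delta\chi)(\gamma y),\qquad\big(\chi(\gamma y)-\chi(\gamma o)\big)v(\gamma y)
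\]
satisfy \eqref{e:keps}. For the first one, write $d\chi$ as a limit of difference quotients. The constant $K$ is uniform for the first two, and is $Cr(y)e^{r(y)/32}$ for the third.

Since $\chi fv\in W^2$, we may pair it with $La+\lambda*b=0$ and obtain
\begin{align*}
\int\chi\,a\,L(fv)+\sum_\gamma\chi(\gamma o)\lambda(\gamma)c(\gamma)
={}&2\int av\,d\chi\cdot df+\int fa\,(2d\chi\cdot dv+v\Delta\chi)\\
&-\int b(y)\sum_\gamma f(\gamma y)\lambda(\gamma)\big(\chi(\gamma y)-\chi(\gamma o)\big)v(\gamma y)\,dy .
\end{align*}
The first term on the right is $O(\eps)$. Write the second as an integral over $y\in\cF$ of a sum over the orbit $\Gamma y$, using an orthonormal frame at $y$. Then the last two terms tend to $0$ by \eqref{e:obs} and dominated convergence.
\end{proof}

Let $u,v$ be tempered solutions of $Lu=Lv=0$. Their current $J(u,v)=u\,dv-v\,du$ has zero divergence. For a polynomial $f$ in $z$ and $\bar z$, we have $|df|\le Ce^{-r}$, and we define the \emph{flux}
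\[
J_f(u,v)=\int df\cdot J(u,v).
\]
We say that $(u,v)$ has \emph{no flux} if $J_f(u,v)=0$ for all such $f$.

\begin{lem}\label{l:stream}
Suppose that $(u,v)$ has no flux.
\begin{enumerate}[\rm (a)]
\item There is a unique function $\psi=\psi(u,v)$ such that $d\psi=*J(u,v)$ and
\[
\int w|\psi|\le2\int w\,|J(u,v)|
\]
for every $w>0$ whose logarithm is $\frac12$-Lipschitz. It is the only primitive of $*J(u,v)$ with $e^{-r/2}\psi\in L^1$.
\item If $f$ and $f'$ are admissible, then
\[
\int f'v\,L(fu)=\int uv\,df\cdot df'+\int\psi(u,v)\,df'\wedge df .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\psi$ be a primitive of the closed form $*J$, and use polar coordinates $(r,\vartheta)$. Since $e^{-r}J\in L^1$, the functions $\psi(r,\cdot)$ converge in $L^1(d\vartheta)$ to some $\psi_\infty$ as $r\to\infty$. By Stokes' theorem,
\[
0=J_f(u,v)=\int df\wedge d\psi=-\int_{\partial\D}\psi_\infty\,\partial_\vartheta f\,d\vartheta .
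\]
So $\psi_\infty$ is a constant, which we subtract. Then $|\psi(r,\vartheta)|\le\int_r^\infty|J|(s,\vartheta)\,ds$ for almost every $\vartheta$. The inequality follows, because $w(r,\vartheta)\sinh r\le e^{-(s-r)/2}w(s,\vartheta)\sinh s$ for $r\le s$. Uniqueness holds since $e^{-r/2}\notin L^1$.

(b) Integrating by parts the term containing $\Delta f$ gives
\[
\int f'v\,(-2df\cdot du-u\Delta f)=\int uv\,df\cdot df'+\int f'\,df\wedge d\psi .
\]
Now apply Stokes' theorem to $\psi f'df$. In both steps the form and its differential are integrable, so there is no boundary term.
\end{proof}

\section{The flux at infinity}

The aim of this section is to show that two non-zero invariant spaces of tempered solutions always have some flux between them.

Fix a holomorphic $1$-form $\omega$ on $M$ with simple zeros. Let $Z\subset\D$ be the zero set of its lift, and let $\Phi=\varphi+i\theta$ be a primitive of $\omega$ on $\D$. For $t\in\C$, the operator
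\[
L_t=e^{-t\varphi}Le^{t\varphi}=L-2t\,d\varphi\cdot d-t^2|d\varphi|^2
\]
commutes with $\Gamma$. We first bound it from below, up to a module of small dimension.

\begin{lem}\label{l:carleman}
There is a sequence of real numbers $t\to+\infty$, with modules $\cB_t$ and bounded equivariant maps $Q_t:W^2\to\cB_t$, such that $\dim_\Gamma\cB_t\to0$ and
\[
\|a\|\le t^{-2/3}\|L_ta\|\qquad\text{for all }a\in\ker Q_t .
\]
\end{lem}
\begin{proof}
\emph{Step 1.} For $t\ge1$ and $1$-forms $\beta,\beta'$ in $W^1$, we claim that
\begin{equation}\label{e:osc}
|\langle\beta',e^{2it\theta}\beta\rangle|\le Ct^{-9/10}\|\beta\|_{W^1}\|\beta'\|_{W^1}.
\end{equation}
The function $\delta=|d\theta|$ is comparable to the distance to $Z$. So $\|\delta^{-9/10}\beta\|\le C\|\beta\|_{W^1}$ by the local H\"older and Sobolev inequalities. Split the integral with a smooth cutoff in $\sqrt t\,\delta$. The part where $\delta\le2t^{-1/2}$ obeys \eqref{e:osc} directly. After one integration by parts along $\nabla\theta$, the other part is at most
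\[
\frac Ct\int_{\delta\ge t^{-1/2}}\Big(\delta^{-1}\big(|\nabla\beta||\beta'|+|\beta||\nabla\beta'|\big)+\delta^{-2}|\beta||\beta'|\Big),
\]
which obeys it too.

\emph{Step 2.} Let $\cB$ be the module of $L^2$ holomorphic $1$-forms on $\D$, which has finite $\Gamma$-dimension. Let $\Pi_\cB$ be the projection onto it, and put $T_t=\Pi_\cB e^{2it\theta}|_\cB$. Since $\theta-\gamma\theta$ is constant, $|T_t|$ commutes with $\Gamma$. Let $\cB_t$ be its spectral subspace for $[0,t^{-11/10}]$, with projection $\Pi_t$.

The critical points of $\theta$ are the points of $Z$, and they are non-degenerate saddles. Apply the stationary phase formula on each piece of a periodic partition of unity, and sum the remainders using Cauchy's estimates. We get
\[
t\langle h',T_th\rangle=\sum_{p\in Z}c_p\,e^{2it\theta(p)}\langle h'(p),h(p)\rangle+O(t^{-1})\|h\|\|h'\|,
\]
where $c_p>0$ is $\Gamma$-invariant and $\sum_p|h(p)|^2\le C\|h\|^2$. By Dirichlet's approximation theorem and a diagonal argument, there is a sequence $t\to+\infty$ along which $e^{2it\theta(p)}\to1$ for every $p\in Z$. Along it, $tT_t^*$ converges strongly to the operator $T\ge0$ defined by $\langle h,Th\rangle=\sum_pc_p|h(p)|^2$.

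If $Th=0$, then $h/\omega$ is a holomorphic function. It belongs to $L^2$, by the mean value inequality near $Z$. It is therefore zero, because the circular means of its squared modulus are non-decreasing and $\D$ has infinite area. So $T$ has dense range. Since $\|\Pi_t\,tT_t^*\|\le t^{-1/10}$, we have $\Pi_tT\to0$ strongly, hence $\Pi_t\to0$ strongly. As $\dim_\Gamma\cB<\infty$, this implies $\dim_\Gamma\cB_t\to0$.

\emph{Step 3.} Given $a\in W^2$, put $F=e^{-t\varphi}\Delta(e^{t\varphi}a)=qa-L_ta$ and
\[
\alpha=e^{-t\Phi}\partial(e^{t\varphi}a)=e^{-2it\theta}\partial(e^{it\theta}a),\qquad\beta=\partial\Delta^{-1}(e^{-it\theta}F).
\]
Then $\|\beta\|_{W^1}\le C\|F\|$ and $\bar\partial\alpha=\bar\partial\beta$, so that $h=\alpha-\beta\in\cB$. Define $Q_ta=\Pi_th$. This map is equivariant once the action on $\cB_t$ is multiplied by the unitary character $e^{-it(\theta-\gamma\theta)}$. This does not change $\dim_\Gamma\cB_t$.

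The space $\partial W^1$ is orthogonal to $\cB$ and contains $e^{2it\theta}\alpha$. Thus $T_th=-\Pi_\cB e^{2it\theta}\beta$. The $W^1$ and $L^2$ norms are equivalent on $\cB$, so \eqref{e:osc} gives $\|T_th\|\le Ct^{-9/10}\|F\|$. If $Q_ta=0$, it follows that $\|h\|\le Ct^{1/5}\|F\|$, and so $\|\alpha\|_{W^1}\le Ct^{1/5}\|F\|$. With $b=-\Delta^{-1}(e^{it\theta}a)$, a second use of \eqref{e:osc} yields
\[
\|a\|^2=2\langle\partial b,e^{2it\theta}\alpha\rangle\le Ct^{-7/10}\|a\|\,\|F\| .
\]
Since $\|F\|\le\|L_ta\|+C\|a\|$, the lemma follows for large $t$.
\end{proof}

Let $\cX$ be the Banach space of $1$-forms $\eta$ such that $\eta/\chi_{3/4}$ is bounded in the H\"older space $C^{1,1/2}$, uniformly on unit balls. Define a space $\cY$ of $2$-forms in the same way with $C^{0,1/2}$. Recall that $\chi_{3/4}$ is comparable to $e^{-3r/4}$. Put $d_t\eta=e^{-t\varphi}d(e^{t\varphi}\eta)=d\eta+t\,d\varphi\wedge\eta$.

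\begin{lem}\label{l:inverse}
\begin{enumerate}[\rm (a)]
\item For $t\in\R$, the map $d_t:\cX\to\cY$ has a right inverse of norm at most $C(1+|t|)^C$.
\item There is an entire family $(R_s)_{s\in\C}$ of bounded right inverses of $d_s$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Since $\varphi$ is harmonic, $d_t*(db-tb\,d\varphi)=*(\Delta b-t^2|d\varphi|^2b)$. Let $b$ be the $L^2$ solution of $\Delta b-t^2|d\varphi|^2b=F$. If $|F|\le\chi_{3/4}$, then $|b|\le(-\Delta)^{-1}\chi_{3/4}\le\frac{16}3\chi_{3/4}$, by the maximum principle and \eqref{e:chi}. Schauder estimates on balls of radius $(1+|t|)^{-1}$ give the claim.

(b) Multiplication by $e^{i\varphi\operatorname{Im}s}$ is an isomorphism of $\cX$ and of $\cY$, so every $d_s$ is right invertible. By the Allan--Shubin theorem, a holomorphic family of right invertible operators between Banach spaces, defined on a domain of $\C$, has a holomorphic right inverse on that domain \cite{All,Sh}; see also \cite{Iv}.
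\end{proof}

Now let $u,v$ be tempered solutions such that $(\gamma u,v)$ has no flux for any $\gamma\in\Gamma$. Given $t\in\C$ and $\eta,\eta'\in\cX$, define
\begin{align*}
b&=-2\eta\cdot du-(\dv\eta+t\,d\varphi\cdot\eta)\,u,\\
b'&=-2\eta'\cdot dv-(\dv\eta'-t\,d\varphi\cdot\eta')\,v,\\
c(\gamma)&=\int(\gamma u)\,v\;\gamma\eta\cdot\eta'+\int\psi(\gamma u,v)\;\eta'\wedge\gamma\eta .
\end{align*}
Lemma~\ref{l:stream}(a), with $w=e^{-r/4}\,\gamma(e^{-r/4})$, gives
\[
|c(\gamma)|\le C\|\eta\|_\cX\|\eta'\|_\cX\;e^{-|\gamma|/8}\,\big\langle\gamma(e^{-r/8}[u]),e^{-r/8}[v]\big\rangle .
\]
Using \eqref{e:N}, \eqref{e:growth} and both inequalities in \eqref{e:RD}, we obtain
\begin{equation}\label{e:bounds}
\begin{gathered}
N(b)\le C(1+|t|)\|\eta\|_\cX,\qquad N(b')\le C(1+|t|)\|\eta'\|_\cX,\\
\|c\|_{(\infty)}\le C\|\eta\|_\cX\|\eta'\|_\cX .
\end{gathered}
\end{equation}
We thus have two bounded equivariant maps on $W^2\oplus\ell^2$, with values in $L^2$ and $\ell^2$:
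\[
A(a,\lambda)=L_ta+\lambda*b,\qquad A'(a,\lambda)(\gamma)=\int a\,\gamma b'+\sum_{\gamma_1}\lambda(\gamma\gamma_1)c(\gamma_1).
\]
They are the rows of the block operator mentioned in the introduction.

\begin{prp}\label{p:kernel}
If $t>0$ and $d_t\eta=d_{-t}\eta'=0$, then $\dim_\Gamma(\ker A\cap\ker A')\ge1$.
\end{prp}
\begin{proof}
Put $\eta_s=\eta-R_sd_s\eta$ and $\eta'_s=\eta'-R_{-s}d_{-s}\eta'$. These forms are entire in $s$, satisfy $d_s\eta_s=d_{-s}\eta'_s=0$, and equal $\eta,\eta'$ at $s=t$. Let $b_s,b_s',c_s,A_s,A'_s$ be associated with $(s,\eta_s,\eta'_s)$. By \eqref{e:bounds}, $A_s$ and $A_s'$ are entire in operator norm.

\emph{Step 1.} We show that $\ker A_s\subset\ker A'_s$ when $s\in i\R$. Choose $f,f'$ with $df=e^{s\varphi}\eta_s$ and $df'=e^{-s\varphi}\eta'_s$. They are admissible because $|e^{s\varphi}|=1$. Let $\varphi_\gamma$ be the constant $\varphi-\gamma\varphi$. We have
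\[
L(fu)=e^{s\varphi}b_s,\qquad L(f'v)=e^{-s\varphi}b_s',\qquad\int f'v\;\gamma L(fu)=e^{-s\varphi_\gamma}c_s(\gamma),
\]
the last identity being Lemma~\ref{l:stream}(b) for $\gamma u$ and $\gamma f$. Suppose that $A_s(a,\lambda)=0$. Put $\tilde a=e^{s\varphi}a$ and $\tilde\lambda(\gamma)=e^{s\varphi_\gamma}\lambda(\gamma)$. Then $L\tilde a+\tilde\lambda*L(fu)=0$. Lemma~\ref{l:green}, applied with $f'$, gives
\[
\int ab_s'+\sum_\gamma\lambda(\gamma)c_s(\gamma)=0 .
\]
The same holds for all translates of $(a,\lambda)$, which means that $A'_s(a,\lambda)=0$.

\emph{Step 2.} We reduce to finite $\Gamma$-dimension. Fix $R>t$, and let $\Pi=\one_{[0,\Lambda]}(-\Delta)$. Since $L_s+\Delta$ has order one, we may take $\Lambda$ so large that $(1-\Pi)L_s$ is an isomorphism from $(1-\Pi)W^2$ to $(1-\Pi)L^2$ for all $|s|\le2R$. The equation $(1-\Pi)A_s(a,\lambda)=0$ then determines $(1-\Pi)a$ from
\[
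(\Pi a,\lambda)\in\mathcal N=\Ran\Pi\oplus\ell^2,\qquad\dim_\Gamma\mathcal N<\infty .
\]
Substituting in $(\Pi A_s,A'_s)$, we get a holomorphic family $S(s)$ of equivariant operators on $\mathcal N$, with $\ker S(s)$ isomorphic to $\ker A_s\cap\ker A_s'$. For imaginary $s$, Step~1 shows that $\ker S(s)$ is the kernel of the first component $\mathcal N\to\Ran\Pi$. So it has dimension at least $1$.

\emph{Step 3.} For $0<\eps<1$, the function $\ell_\eps(s)=\tr_\Gamma\log(S(s)^*S(s)+\eps)$ is subharmonic. Indeed, if $Y$ is the column with entries $S$ and $\sqrt\eps$, and $\dot Y=\partial_sY$, then
\[
\partial_s\partial_{\bar s}\ell_\eps=\tr_\Gamma\big[(Y^*Y)^{-1}\dot Y^*\big(1-Y(Y^*Y)^{-1}Y^*\big)\dot Y\big]\ge0 .
\]
Consider the half-disc $\{|s|<R,\ \operatorname{Re}s>0\}$. We have $\ell_\eps\le C$ on its arc and $\ell_\eps\le C+\log\eps$ on its diameter, with $C$ independent of $\eps$. Hence $\ell_\eps(t)\le C+h_R\log\eps$, where $h_R$ is the harmonic measure of the diameter seen from $t$. As $\eps\to0$, the quotient $\ell_\eps(t)/\log\eps$ tends to $\dim_\Gamma\ker S(t)$ by dominated convergence. Therefore $\dim_\Gamma(\ker A\cap\ker A')\ge h_R$, and $h_R\to1$ as $R\to\infty$.
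\end{proof}

\begin{thm}\label{t:flux}
Let $\cU$ and $\cV$ be non-zero $\Gamma$-invariant vector spaces of tempered solutions of $Lu=0$. Then $J_f(u,v)\ne0$ for some $u\in\cU$, $v\in\cV$ and some polynomial $f$.
\end{thm}
\begin{proof}
Suppose not. Then $\psi(u,v)$ is defined and bilinear on $\cU\times\cV$.

\emph{Step 1.} Let $\omega$ be as above and $p\in Z$. We claim that
\begin{equation}\label{e:claim}
u(p)v(p)=0\quad\Longrightarrow\quad\psi(u,v)(p)=0 .
\end{equation}
Normalize $\Phi(p)=0$, and choose a holomorphic coordinate $\zeta=\zeta_1+i\zeta_2$ near $p$ with $\Phi=\zeta^2$. Thus $\varphi=\zeta_1^2-\zeta_2^2$. Let $\rho$ be a cutoff supported in this chart and equal to $1$ near $p$, whose translates have disjoint supports. For large $t$, put
\[
\eta^0=\sqrt t\,\rho\,e^{-t|\zeta|^2}d\zeta_2,\qquad\eta'^0=\sqrt t\,\rho\,e^{-t|\zeta|^2}d\zeta_1 .
\]
Their norms in $\cX$ grow polynomially in $t$. The forms $e^{t\varphi}\eta^0$ and $e^{-t\varphi}\eta'^0$ are closed near $p$, so $d_t\eta^0$ and $d_{-t}\eta'^0$ are exponentially small in $\cY$. By Lemma~\ref{l:inverse}(a), there are $\eta,\eta'$, exponentially close to $\eta^0,\eta'^0$ in $\cX$, with $d_t\eta=d_{-t}\eta'=0$.

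By \eqref{e:bounds}, we may estimate $b,b',c$ using $\eta^0,\eta'^0$ in place of $\eta,\eta'$, up to exponentially small errors. The function $b^0$ so obtained has disjoint translates, so $N(b^0)=\|b^0\|$. On its support,
\[
|b^0|\le C\sqrt t\,e^{-t|\zeta|^2}\big(|du|+(1+t|\zeta|)|u|\big).
\]
Hence $N(b)=O(\sqrt t)$, and $N(b)=O(1)$ if $u(p)=0$. The same holds for $b'$ and $v$. Next, $\eta^0\cdot\eta'^0=0$, and $c^0$ is supported at the identity $e$. So
\[
c^0=\delta_e\int\psi(u,v)\,t\rho^2e^{-2t|\zeta|^2}d\zeta_1\wedge d\zeta_2,\qquad\Big\|c-\frac\pi2\psi(u,v)(p)\,\delta_e\Big\|_{(\infty)}\to0 .
\]

Take $t$ in the sequence of Lemma~\ref{l:carleman}, so large that $\dim_\Gamma\cB_t<1$. By Proposition~\ref{p:kernel}, there is $(a,\lambda)\ne0$ in $\ker A\cap\ker A'$ with $Q_ta=0$. The equation $A(a,\lambda)=0$ gives $\|a\|\le t^{-2/3}N(b)\|\lambda\|$. In particular $\lambda\ne0$. The equation $A'(a,\lambda)=0$ then gives
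\[
\Big(\frac\pi2|\psi(u,v)(p)|-o(1)\Big)\|\lambda\|\le N(b')\|a\|\le t^{-2/3}N(b)N(b')\|\lambda\| .
\]
If $u(p)v(p)=0$, the right side is $O(t^{-1/6})\|\lambda\|$. This proves \eqref{e:claim}.

\emph{Step 2.} We let $\omega$ vary. The canonical system of $M$ has no base point, so there are holomorphic forms $\omega_1,\omega_2$ with no common zero. Their quotient is not constant, as the genus is at least two. For every regular value $s\in\C$ of $\omega_1/\omega_2$, the form $\omega_1-s\omega_2$ has simple zeros. Hence \eqref{e:claim} holds for a dense set of points $p$, and for all $u\in\cU$, $v\in\cV$.

Fix non-zero $u_0\in\cU$ and $v_0\in\cV$. The open set $\Omega=\{u_0v_0\ne0\}$ is dense, by unique continuation. On $\Omega$, put $\sigma=\psi(u_0,v_0)/(u_0v_0)$. By \eqref{e:claim}, bilinearity and continuity, $\psi(u,v)=\sigma uv$ on $\Omega$. That is,
\begin{equation}\label{e:sigma}
d(\sigma uv)=*(u\,dv-v\,du)\qquad(u\in\cU,\ v\in\cV).
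\end{equation}

\emph{Step 3.} If $\cU$ were one-dimensional, the bounded function $|u_0|$ would be periodic, which contradicts \eqref{e:growth}. So there is $u_1\in\cU$ independent of $u_0$. Put $w=u_1/u_0$. Comparing \eqref{e:sigma} for $(u_0,v_0)$ and $(wu_0,v_0)$, we find $*dw=-\sigma\,dw$. By unique continuation, $dw\ne0$ on a dense subset of $\Omega$. Since $*^2=-1$, we get $\sigma^2=-1$, and so $\sigma$ is locally constant. Now \eqref{e:sigma} reads
\[
v_0\,(\sigma+*)du_0+u_0\,(\sigma-*)dv_0=0 .
\]
The two terms lie in different eigenspaces of $*$, so $*du_0=-\sigma\,du_0$. Thus $u_0$ is harmonic on $\Omega$, and hence on $\D$. The circular means of $|u_0|^2$ are then non-decreasing, which contradicts \eqref{e:growth}.
\end{proof}

\section{The spectral measure and the Poisson kernel}

In this section, unmarked norms and scalar products of functions are those of $\sH$. The formula defining $J_f$ also makes sense for $u,v\in W^2$, and then
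\begin{equation}\label{e:comm}
J_f(u,v)=\int f\,(u\,Hv-v\,Hu)\,dv_g .
\end{equation}

\begin{thm}[Absolute continuity]\label{t:main}
For every bounded interval $I_0$ there is $C$ such that $\mu(I)\le C|I|$ for all Borel sets $I\subset I_0$. The spectrum of $H$ is purely absolutely continuous.
\end{thm}
\begin{proof}
It suffices to prove the bound for intervals. If it fails, there are intervals $I_n\subset I_0$ with $\mu(I_n)/|I_n|\to\infty$. Since $\mu(I_0)<\infty$, we may assume that they converge to a point $E$. Choose $x_n\in\overline\cF$ at which $\one_{I_n}(H)(x,x)$ equals its mean value, and put
\[
u_n=\frac{\one_{I_n}(H)(\cdot,x_n)}{\mu(I_n)} .
\]
Then $u_n(x_n)=\mu(I_n)\|u_n\|^2=1/\vol_g(M)$. By Lemma~\ref{l:temp}, $u_n$ is bounded in $\|\cdot\|_T$ and in every $C^k$, and $(H-E)u_n\to0$ uniformly. So a subsequence converges locally smoothly to a non-zero tempered solution $u$ of $Hu=Eu$.

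We may subtract any constant from $H$ in \eqref{e:comm}. Subtracting a point of $I_n$, we get, for every polynomial $f$ and all $\gamma,\gamma'\in\Gamma$,
\[
|J_f(\gamma u_n,\gamma'u_n)|\le2\|f\|_\infty|I_n|\,\|u_n\|^2\le C\frac{|I_n|}{\mu(I_n)}\longrightarrow0 .
\]
By \eqref{e:growth}, the tails of the integrals defining $J_f$ are uniformly small. Hence $J_f(\gamma u,\gamma'u)=0$. This contradicts Theorem~\ref{t:flux}, with $\cU=\cV$ the span of $\Gamma u$.

Finally, a Lebesgue-null set $I$ has $\mu(I)=0$, and therefore $\one_I(H)=0$.
\end{proof}

We turn to the consequences. Let $\sH_*$ be the Hilbert space defined by the norm $\|u\|_*^2=\int(1+r)^{-4}(|u|^2+|du|^2)$. Then $\|u\|_*\le C\|u\|_T$ by \eqref{e:growth}, and each $J_f$ is a bounded bilinear form on $\sH_*$. Write $a(\tau)=e^{-i\tau H}a$. The next lemma follows Kato's theory of smooth operators \cite{Ka}. It says that waves leave every compact set and acquire a direction at infinity.

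\begin{lem}\label{l:scatt}
Let $I_0$ be a bounded interval and $a,b\in\Ran\one_{I_0}(H)$.
\begin{enumerate}[\rm (a)]
\item There is a function $E\mapsto a_E$ in $L^2(I_0;\sH_*)$ such that $F(H)a=\int F(E)a_E\,dE$ for bounded Borel $F$. For almost every $E$, $a_E$ is tempered and $Ha_E=Ea_E$. Moreover $\int_\R\|a(\tau)\|_*^2\,d\tau\le C\|a\|^2$.
\item For $f\in C(\overline\D)$, the strong limits $\Theta_\pm(f)=\lim_{\tau\to\pm\infty}e^{i\tau H}fe^{-i\tau H}$ exist. They define two representations of $C(\partial\D)$ which commute with $H$.
\item If $f$ is a polynomial, then $\langle b,(\Theta_+(f)-\Theta_-(f))a\rangle=2\pi i\int J_f(a_E,\overline{b_E})\,dE$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\mu_a(I)=\|\one_I(H)a\|^2$. By Lemma~\ref{l:temp} and Theorem~\ref{t:main},
\begin{equation}\label{e:dens}
\|\one_I(H)a\|_{C^k}+\|\one_I(H)a\|_T\le C|I|^{1/2}\mu_a(I)^{1/2}.
\end{equation}
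So $I\mapsto\one_I(H)a$ is an absolutely continuous $\sH_*$-valued measure of finite variation. Its density is $a_E=\lim\one_I(H)a/|I|$ almost everywhere, where the interval $I$ shrinks to $E$. By \eqref{e:dens}, $a_E$ is a smooth solution and $\|a_E\|_T^2\le C\,d\mu_a/dE$. The last claim follows from Plancherel's theorem.

(b) For a polynomial $f$, formula \eqref{e:comm} gives
\begin{equation}\label{e:deriv}
\frac{d}{d\tau}\langle b(\tau),fa(\tau)\rangle=iJ_f\big(a(\tau),\overline{b(\tau)}\big).
\end{equation}
By (a), the integral of the right side over $[\tau_1,\tau_2]$ is at most $C\|b\|(\int_{\tau_1}^{\tau_2}\|a(\tau)\|_*^2d\tau)^{1/2}$. Enlarging $I_0$, choose $F\in C_c(\R)$ supported in $I_0$ with $F(H)a=a$. Then $F(H)e^{i\tau H}fa(\tau)$ converges as $\tau\to\pm\infty$. The commutator $[f,F(H)]$ is compact: this is clear for resolvents, as the coefficients of $[H,f]$ vanish at infinity, and follows in general by the Stone--Weierstrass theorem. Since $a(\tau)\to0$ weakly, we get $(1-F(H))fa(\tau)\to0$. So the limits exist, and by density they exist on $\sH$ for all $f\in C(\overline\D)$. They are $*$-homomorphisms commuting with $e^{i\tau H}$. They vanish when $f|_{\partial\D}=0$, because $fF(H)$ is then compact.

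(c) Integrate \eqref{e:deriv} over $\R$ and use Plancherel's theorem.
\end{proof}

The expansion now follows by the standard construction of generalized eigenfunctions \cite[Chapter 15]{BSU}, applied to the pair $(H,\Theta_+)$. Write $G_z=(H-z)^{-1}$.

\begin{thm}[Fourier transform]\label{t:fourier}
There are a finite measure $d\nu_E(\xi)\,dE$ on $\R\times\partial\D$, a measurable field of Hilbert spaces $\mathcal K_{E,\xi}$, and smooth functions $P_{E,\xi}:\D\to\mathcal K_{E,\xi}$ with $HP_{E,\xi}=EP_{E,\xi}$, such that the following hold.
\begin{enumerate}[\rm (i)]
\item The transform $\widehat a_\xi(E)=\int a\,P_{E,\xi}\,dv_g$, defined for $a\in C_c^\infty(\D)$, extends to a unitary map from $\sH$ onto $\int^\oplus\mathcal K_{E,\xi}\,d\nu_E(\xi)\,dE$. It turns $H$ into multiplication by $E$.
\item For every bounded Borel function $F$ with compact support,
\[
F(H)(x,y)=\iint F(E)\,\langle P_{E,\xi}(x),P_{E,\xi}(y)\rangle\,d\nu_E(\xi)\,dE .
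\]
\item For $a,b\in\sH$, $F\in C_c(\R)$ and $f\in C(\overline\D)$,
\[
\lim_{\eps\downarrow0}\frac\eps\pi\int F(E)\langle G_{E+i\eps}b,f\,G_{E+i\eps}a\rangle\,dE=\iint F(E)f(\xi)\langle\widehat b_\xi(E),\widehat a_\xi(E)\rangle\,d\nu_E(\xi)\,dE .
\]
\end{enumerate}
\end{thm}
By (iii), the measures $\langle P_{E,\xi}(x),P_{E,\xi}(y)\rangle\,d\nu_E(\xi)\,dE$ are determined by the Green function near the boundary, and do not depend on any choice.
\begin{proof}
Let $U$ be a unitary map from $\sH$ onto a direct integral over $\R\times\partial\D$, which turns $H$ into $E$ and $\Theta_+(f)$ into $f(\xi)$. We take as base measure a joint spectral measure of maximal type. Its first marginal is absolutely continuous by Theorem~\ref{t:main}, so it has the form $d\nu_E(\xi)\,dE$.

Let $k_x=e^{-H}(\cdot,x)$ and put $P_{E,\xi}(x)=e^E(Uk_x)(E,\xi)$. The map $x\mapsto k_x$ is smooth with values in $\sH$. By Fubini's theorem and the Sobolev embedding, $P_{E,\xi}$ has a version which is smooth in $x$ for almost every $(E,\xi)$. Applying $H$ to $k_x$ in the variable $x$ gives the vector $Hk_x$, so $HP_{E,\xi}=EP_{E,\xi}$. The identity $e^{-H}a=\int a(x)k_x\,dv_g(x)$ shows that $Ua=\widehat a$, which is (i). Item (ii) follows from $F(H)(x,y)=\langle k_x,e^{2H}F(H)k_y\rangle$.

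For (iii), Plancherel's theorem gives
\[
\frac\eps\pi\int\langle G_{E+i\eps}b,fG_{E+i\eps}a\rangle\,dE=2\eps\int_0^\infty e^{-2\eps\tau}\langle b(\tau),fa(\tau)\rangle\,d\tau\longrightarrow\langle b,\Theta_+(f)a\rangle .
\]
Apply this to $F(H)a$. On the left we may replace $F(H)$ by $F(E)$, since
\[
\frac\eps\pi\int\|(F(H)-F(E))G_{E+i\eps}a\|^2\,dE\longrightarrow0
\]
by the spectral theorem and the uniform continuity of $F$.
\end{proof}

\begin{thm}[Irreducibility]\label{t:irr}
Every bounded operator on $\sH$ which commutes with $\Gamma$ and with $H$ is a function of $H$. Equivalently, in the direct integral $\sH=\int^\oplus\sH_E\,dE$ which diagonalizes $H$, almost every non-zero $\sH_E$ is an irreducible representation of $\Gamma$.
\end{thm}
\begin{proof}
It suffices to consider an orthogonal splitting $\Ran\one_{I_0}(H)=\sH_1\oplus\sH_2$, invariant under $\Gamma$ and $H$, with $I_0$ bounded. We must show that the projection $\Pi$ onto $\sH_1$ is a spectral projection.

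We first show that $\langle b,\Theta_\pm(f)a\rangle=0$ for $a\in\sH_1$, $b\in\sH_2$ and polynomials $f$. The argument is in the spirit of Ozawa's proof of solidity \cite{Oz}. We may assume that $a$ and $b$ are bounded vectors. The kernel of $\Pi$ belongs to $L^2(\cF\times\D)$. Let $\Pi_R$ be its truncation to $d(x,y)\le R$. Then $\epsilon_R^2=\tr_\Gamma(\Pi-\Pi_R)^2$ tends to $0$ as $R\to\infty$. By the trace property, $\|(\Pi-\Pi_R)a(\tau)\|\le\epsilon_RN(a)$ for all $\tau$, and likewise for $b$. Hence, uniformly in $\tau$,
\[
\langle b(\tau),fa(\tau)\rangle=\langle b(\tau),[f,\Pi]a(\tau)\rangle=\langle b(\tau),[f,\Pi_R]a(\tau)\rangle+O(\epsilon_R).
\]
The operator $[f,\Pi_R]$ is Hilbert--Schmidt, because $|f(x)-f(y)|\le C_Re^{-r(x)}$ when $d(x,y)\le R$. Letting $\tau\to\pm\infty$ and then $R\to\infty$ proves the assertion.

Now apply Lemma~\ref{l:scatt}(c) to $F(H)a$ and $b$, with $F$ arbitrary. We get $J_f(a_E,\overline{b_E})=0$ for almost every $E$. Let $f$ run over the monomials, and let $a,b$ run over countable dense $\Gamma$-invariant subsets of $\sH_1,\sH_2$. Let $\cU_E$ be the span of the $a_E$, and $\cV_E$ that of the $\overline{b_E}$. By Theorem~\ref{t:flux}, for almost every $E$ one of these two spaces is zero. Put $S=\{E\in I_0:\cV_E=0\}$. Then $\one_S(H)$ vanishes on $\sH_2$ and $\one_{I_0\setminus S}(H)$ vanishes on $\sH_1$. Thus $\Pi=\one_S(H)$.
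\end{proof}

\end{document}
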